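\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maindefinition}{Definition}
\renewcommand{\themaindefinition}{\Alph{maindefinition}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathrm{U}(1)}
\def\h{\mathrm{H}}
\def\ol#1{\overline{#1}}
\def\ip#1#2{\langle #1,#2\rangle}

\title{Descent for Segal's Elliptic Objects\\[1ex]
\Large Mayer--Vietoris Gluing and Twisted Sectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An elliptic object in the sense of Segal assigns Hilbert spaces to the loops in a manifold and vectors to the conformal surfaces in it. Such objects have been expected to lack the Mayer--Vietoris property unless they are extended to intervals and points. We prove that unitary elliptic objects with a unique vacuum have this property without any extension. We work with oriented surfaces and an arbitrary conformal anomaly. For a general open cover, the only obstruction to gluing is a class in $\h^3(M,\T)$, and the result is unique up to flat gerbes. It follows that concordance classes of elliptic objects have a classifying space. It also follows that every symmetry of such a conformal field theory, rational or not, has a twisted sector.
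\end{abstract}

\tableofcontents

\section{Summary}

Geometry on the free loop space $LM$ is not visibly local in $M$: if $M=U\cup V$, most loops lie neither in $U$ nor in $V$. For line bundles this difficulty is resolved by Waldorf's transgression--regression theorems \cite{W2,W3}. They identify bundles over $LM$ that carry a fusion product and a superficial connection (or a thin structure) with gerbes over $M$, and gerbes can be glued.

The same question in infinite rank is a basic problem in the search for geometric cocycles for elliptic cohomology. Segal \cite{Se88} proposed as cocycles the conformal field theories over $M$, which he called \emph{elliptic objects}. They assign a Hilbert space $H_\gamma$ to every loop $\gamma$ in $M$, and an operator to every Riemann surface mapped to $M$. The transgression of a gerbe with connection is an example of rank one. Stolz and Teichner singled out excision as the obstacle to this proposal \cite[Section 1.1]{ST}: theories over $U$ and $V$ do not seem to determine $H_\gamma$ when $\gamma$ runs through both sets. This led them to add von Neumann algebras for points and bimodules for paths. Since then it has been expected that Mayer--Vietoris sequences require field theories extended down to points; see for instance \cite{BE}. For fully extended theories, locality and the existence of classifying spaces are theorems of Grady and Pavlov \cite{GP}.

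We show that for unitary theories with a unique vacuum no extension is needed. Write $\mathcal{E}ll(M)$ for the groupoid of these theories. Theorem \ref{th:A} states that restriction
\begin{equation*}
\mathcal{E}ll(U\cup V)\longrightarrow \mathcal{E}ll(U)\times^{h}_{\mathcal{E}ll(U\cap V)}\mathcal{E}ll(V)
\end{equation*}
to the homotopy fibre product is essentially surjective and full. Theorem \ref{th:B} solves the gluing problem for arbitrary open covers. Existence, uniqueness and automorphisms are governed by $\h^3$, $\h^2$ and $\h^1$ of $M$ with coefficients in $\T$, just as for the category of gerbes with connection in which 2-isomorphic morphisms are identified. Theorem \ref{th:C} provides a classifying space. Theorem \ref{th:D} applies these results to a single conformal field theory with a group of symmetries.

The main idea is a substitute for the fusion product. Let $I,J,K$ be three paths with common end points, lying in $U$, $V$ and $U\cap V$, respectively. If a surface contains the loop $I\cup\ol J$, attach to it a sphere containing $K$, by two long tubes at the common end points. In the new surface the loop is replaced by the two disjoint loops $I\cup\ol K$ and $K\cup \ol J$, whose Hilbert spaces are known. Only the vacuum propagates through a long tube, so in the limit all amplitudes are multiplied by the same positive number. This proves that the glued partition function is reflection positive, and that it factorizes, along loops that lie in neither open set.

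Several ingredients come from earlier work. Long tubes are the familiar degenerations of Friedan and Shenker \cite{FS}. Hilbert spaces are recovered from amplitudes by the universal construction \cite{BHMV}. The closest recent result is that of McNamara and Wang \cite{MW}, who reconstruct a unitary field theory from a reflection positive partition function, including the states that no manifold prepares. Positivity is their hypothesis, while here it is the main thing to be proved. Our Section \ref{sec:charged} is an elementary abelian counterpart of their recovery of missing states. The relation between gerbes and rank one field theories is studied in \cite{BTW}.

Our surfaces are oriented and our Hilbert spaces are ungraded, and we require continuous rather than smooth dependence on the map. The spin and supersymmetric variants of \cite{Se88,ST} are not treated. Nor do we identify the resulting theory with elliptic cohomology; see the comment after Theorem \ref{th:C}. Appendix \ref{app:B} shows that the sewing law alone does not imply Theorem \ref{th:A}.

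\section{Results of this Article}

\subsection{Main Theorems}

By a \emph{space} we mean an open subset of a simplicial complex, of any cardinality and with the weak topology. A map from a compact manifold to a space has its image in a finite subcomplex, which we place linearly in some $\R^N$. Thus Lipschitz maps make sense. We write $\varphi_n\to\varphi$ if the maps take values in one finite subcomplex, are uniformly Lipschitz, and converge in the Sobolev space $W^{1,2}$. They then converge uniformly. Piecewise smooth maps preserve this convergence (Appendix \ref{app:A}). In particular, smooth manifolds can be regarded as spaces, and the choice of a smooth triangulation plays no role.

A \emph{curve over} $M$ is a closed, oriented, real-analytic 1-manifold, possibly empty or disconnected, with a Lipschitz map to $M$. Riemann surfaces are compact, may have boundary, and are sewn along real-analytic diffeomorphisms. A bar denotes reversal of orientation.

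An \emph{anomaly} $\Lambda$ assigns functorially a complex line $\Lambda(\Sigma)$ to every Riemann surface. It comes with natural, associative and symmetric isomorphisms
\[
\Lambda(\Sigma_1)\otimes\Lambda(\Sigma_2)\cong\Lambda(\Sigma_1\cup_S\Sigma_2),
\]
where $S$ is a possibly empty union of boundary circles, and with compatible involutive isomorphisms $\Lambda(\ol\Sigma)\cong\ol{\Lambda(\Sigma)}$. The standard examples are built from determinant lines \cite{Se04}. We fix $\Lambda$ throughout. A \emph{surface over} $M$ is a Riemann surface $\Sigma$ with a Lipschitz map $\varphi:\Sigma\to M$ and a non-zero \emph{anomaly element} in $\Lambda(\Sigma)$. When we cut a surface, we write its anomaly element as a product of elements for the pieces.

\begin{maindefinition}
An \emph{elliptic object} $E$ over $M$ consists of Hilbert spaces $H_S$ for all curves $S$ over $M$, and of vectors $E(\Sigma)\in H_{\partial\Sigma}$ for all surfaces $\Sigma$ over $M$, subject to the following axioms.
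\begin{itemize}
\item[(E1)] $H$ is a symmetric monoidal functor from curves and their isomorphisms to Hilbert spaces and unitaries, with compatible involutive identifications $H_{\ol S}=\ol{H_S}$.
\item[(E2)] $E(\Sigma)$ is natural in $\Sigma$ and linear in the anomaly element, and $E(\ol\Sigma)=\ol{E(\Sigma)}$. The vector $E(\Sigma_1\cup_S\Sigma_2)$ is the contraction of $E(\Sigma_1)$ and $E(\Sigma_2)$ along $H_S$.
\item[(E3)] The contractions of the vectors $E(\Sigma)$, where $\partial\Sigma=S\sqcup R$, with vectors in $H_{\ol R}$ span a dense subspace of $H_S$.
\item[(E4)] For closed $\Sigma$, the number $Z(\Sigma,\varphi):=E(\Sigma,\varphi)$ satisfies $Z(\Sigma,\varphi_n)\to Z(\Sigma,\varphi)$ whenever $\varphi_n\to\varphi$.
\item[(E5)] Let $D$ be the unit disc, with a fixed anomaly element, and let $A_t=\{t\le|z|\le1\}$, with the anomaly element for which $A_t\cup D=D$ under scaling. Map both constantly to a point $x\in M$. Then $\Omega_x:=E(D)$ is non-zero, and
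\[
E(A_t)\longrightarrow \|\Omega_x\|^{-2}\,\Omega_x\otimes\ol{\Omega_x}\qquad(t\to0).
\]
\end{itemize}
An isomorphism is a unitary monoidal natural transformation that respects conjugation and the vectors $E(\Sigma)$.
\end{maindefinition}

Axioms (E1) and (E2) are Segal's axioms for a unitary theory, with Hilbert--Schmidt operators written as vectors. Axiom (E3) excludes summands that no surface detects. In the usual notation $E(A_t)=t^{L_0+\ol L_0}$, so (E5) says that the energy is non-negative and the vacuum is unique. Conditions that concern only constant maps, such as holomorphicity of the underlying conformal field theories, may be added; gluing does not affect them.

\begin{maintheorem}\label{th:A}
Let a space $M$ be the union of open sets $U$ and $V$. Let $E_U$ and $E_V$ be elliptic objects over $U$ and $V$, and let $\theta$ be an isomorphism between their restrictions to $U\cap V$. Then there exists an elliptic object $E$ over $M$ with isomorphisms $E|_U\cong E_U$ and $E|_V\cong E_V$ that differ by $\theta$ over $U\cap V$. Any two such objects are related by an isomorphism compatible with these identifications.
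\end{maintheorem}

For general covers we use the following terminology. A \emph{local isomorphism} from $E$ to $E'$ is a global section of the sheaf associated with $O\mapsto \mathrm{Iso}(E|_O,E'|_O)$. A \emph{descent datum} consists of an open cover $\{U_i\}$ of $M$, elliptic objects $E_i$ over $U_i$, and isomorphisms over the double intersections that satisfy the cocycle condition. A \emph{solution} is an elliptic object $E$ over $M$ with compatible local isomorphisms from $E|_{U_i}$ to $E_i$. Cohomology is singular cohomology, and $\T$ is discrete.

\begin{maintheorem}\label{th:B}
Let $M$ be a smooth manifold or a finite-dimensional simplicial complex. Every descent datum on $M$ determines a class in $\h^3(M,\T)$ that vanishes if and only if a solution exists. In that case the isomorphism classes of solutions form a torsor over $\h^2(M,\T)$, which acts by tensoring with flat gerbes. The automorphism group of every solution is $\h^1(M,\T)$.
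\end{maintheorem}

\emph{Concordance} is the equivalence relation on isomorphism classes generated by identifying the two ends of any elliptic object over $M\times[0,1]$.

\begin{maintheorem}\label{th:C}
There exists a simplicial complex $\mathfrak E$ with an elliptic object, such that pullback gives a bijection
\[
[M,\mathfrak E]\;\cong\;\{\text{concordance classes of elliptic objects over }M\}
\]
for every smooth manifold $M$. In particular, concordance classes over $U$ and $V$ that agree over $U\cap V$ extend to $U\cup V$.
\end{maintheorem}

Direct sums do not preserve (E5). One can adjoin them in a local way by considering pairs of a finite covering of $M$ and an elliptic object over its total space. By Theorem \ref{th:C}, such pairs are classified by $\coprod_n (\mathfrak E^n)_{h\mathfrak S_n}$. The group completion of this space is $\Omega^\infty\Sigma^\infty\mathfrak E_+$, by the Barratt--Priddy--Quillen--Segal theorem \cite{Se74}. In this sense elliptic objects do define a generalized cohomology theory. If $\mathfrak E$ is non-empty, that theory contains stable cohomotopy as a summand, so it is not elliptic cohomology. Further relations would have to be imposed, but excision is not what is missing.

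\subsection{Application to Twisted Sectors}

Let $E_0$ be an elliptic object over a point, that is, a unitary conformal field theory with a unique vacuum. Let a discrete group $G$ act on it by automorphisms, and let $B$ be the 4-skeleton of a simplicial model of $BG$. The transition functions of the universal $G$-bundle turn constant copies of $E_0$ into a descent datum on $B$. We call its solutions \emph{couplings} of $E_0$ to $G$-bundles.

\begin{maintheorem}\label{th:D}
There is a class in $\h^3(G,\T)$ that vanishes if and only if $E_0$ admits a coupling to $G$-bundles. In that case the isomorphism classes of couplings form a torsor over $\h^2(G,\T)$. The partition function $Z(\Sigma,\varphi)$ of a coupling depends on $\varphi$ only through the isomorphism class of the $G$-bundle that it classifies.
\end{maintheorem}

For $G=\Z$ and $B=S^1$ both groups vanish. Hence \emph{every} automorphism $g$ of $E_0$ has a coupling, unique up to isomorphism. The Hilbert space $H_g$ of a loop of degree one is the \emph{$g$-twisted sector}. Cutting a rectangular torus in its two directions shows that the trace of a cylinder on $H_g$ equals the trace of $g$ times the transverse cylinder on the untwisted space. This is the modular transformation law for twisted sectors.

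The two cohomology groups are those predicted in physics for the anomaly \cite{DW} and for discrete torsion \cite{Va}. Existence theorems for twisted sectors are known in algebraic frameworks, for instance for automorphisms of finite order of holomorphic $C_2$-cofinite vertex operator algebras \cite{DLM}, and for completely rational conformal nets \cite{Mu}. See \cite{MS} for recent work on twisted representations of general nets. Theorem \ref{th:D} yields amplitudes in all genera, and assumes neither rationality nor finiteness of $G$.

\section{Reconnection of Curves}\label{sec:rec}

\subsection{Surfaces with Small Boundary}

Inner products are antilinear in the first argument. For an elliptic object, (E2) gives $\ip{E(\Sigma)}{E(\Sigma')}=Z(\ol\Sigma\cup\Sigma')$.

\begin{lemma}\label{lem:cont}
Let $E$ be an elliptic object. Suppose $\varphi_n\to\varphi$ and $\psi_n\to\varphi$ on a surface $\Sigma$, with $\varphi_n=\psi_n$ on $\partial\Sigma$. Then $\|E(\Sigma,\varphi_n)\|$ is bounded, and $\|E(\Sigma,\varphi_n)-E(\Sigma,\psi_n)\|\to0$.
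\end{lemma}

\begin{proof}
By (E4) on the double of $\Sigma$, all four inner products of these vectors converge to $\|E(\Sigma,\varphi)\|^2$.
\end{proof}

Elliptic objects pull back along piecewise smooth maps. Only (E3) needs an argument. Precompose the map of a surface with a self-map that collapses an $\epsilon$-collar of $S$ onto $S$ and is the identity outside a $2\epsilon$-collar. By Lemma \ref{lem:cont} the vector changes arbitrarily little. Cutting off the $\epsilon$-collar shows that (E3) already holds with cylinders whose maps factor through $S$.

For the rest of Section \ref{sec:rec} and for Section \ref{sec:proof} we are in the situation of Theorem \ref{th:A}. We put $W=U\cap V$, and identify $E_U$ and $E_V$ over $W$ by means of $\theta$. A curve is \emph{small} if each of its components lies over $U$ or over $V$. For a small curve $R$, let $H_R$ be the tensor product of the given Hilbert spaces of its components.

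A \emph{cut} of a surface $\Sigma$ with small boundary is a decomposition $\Sigma=\Sigma_U\cup\Sigma_V$ along an analytic curve in the interior, with $\Sigma_U$ over $U$ and $\Sigma_V$ over $V$. We define $E(\Sigma)\in H_{\partial\Sigma}$ as the contraction of $E_U(\Sigma_U)$ with $E_V(\Sigma_V)$.

\begin{lemma}\label{lem:small}
Cuts exist, and $E(\Sigma)$ does not depend on the cut. Axiom (E2) holds for surfaces with small boundary, and (E4) holds for all closed surfaces over $M$.
\end{lemma}

\begin{proof}
Let $F_U$ be the union of $\varphi^{-1}(M\setminus V)$ and of the boundary circles that do not lie over $V$. Define $F_V$ in the same way with the roles of $U$ and $V$ exchanged. These compact sets are disjoint from each other and from the remaining boundary circles. Every sufficiently small neighbourhood of $F_U$ bounded by an analytic curve is therefore the part $\Sigma_U$ of a cut. Conversely, for every cut, $\Sigma_U$ is a neighbourhood of $F_U$.

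Given two cuts, choose a third whose part $\Sigma_U$ lies in the interior of both. The regions in between lie over $W$, where the two theories agree. By (E2) for $E_U$ and $E_V$, all three cuts give the same vector.

If two surfaces are sewn along a small curve, cuts close to their sets $F_U$ combine to a cut of the union. This gives the sewing law. The other parts of (E2) are immediate.

Let $\varphi_n\to\varphi$ on a closed surface. Choose two cuts for $\varphi$ such that $\Sigma_U$ lies in the interior of $\Sigma_U'$. Choose a smooth function $\chi:\Sigma\to[0,1]$ equal to $1$ on $\Sigma_U$ and to $0$ on $\Sigma'_V$. Let $r$ be a piecewise linear retraction of a neighbourhood in $\R^N$ onto a finite subcomplex containing all images, and put $\psi_n=r(\chi\varphi_n+(1-\chi)\varphi)$. Then $\psi_n\to\varphi$, and for large $n$ both cuts are cuts for $\varphi_n$ and $\psi_n$. Since $\psi_n=\varphi_n$ on $\Sigma_U$, Lemma \ref{lem:cont} and the first cut give $Z(\varphi_n)-Z(\psi_n)\to0$. Since $\psi_n=\varphi$ on $\Sigma_V'$, the second cut gives $Z(\psi_n)\to Z(\varphi)$.
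\end{proof}

\subsection{Evaluations}

A \emph{decoration} of a surface is a small union $R$ of boundary circles together with a vector in $H_{\ol R}$. Later we will attach further kinds of labels to boundary circles. So we speak of \emph{labelled surfaces}, with the understanding that decorations are always among the permitted labels and that every label has a conjugate. The unlabelled circles form the \emph{free boundary}. A labelled surface is \emph{closed} if its free boundary is empty.

\begin{definition}
An \emph{evaluation} is a complex function $Z$ on closed labelled surfaces with the following properties.
\begin{itemize}
\item[(Z1)] It is invariant under isomorphisms, multiplicative under disjoint unions, compatible with conjugation, linear in the anomaly element, and bounded linear in the decoration.
\item[(Z2)] It does not change if an unlabelled piece $N$ with small boundary is removed from the interior and replaced by the decoration $E(N)$.
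\item[(Z3)] Every labelled surface $\Sigma$ with small free boundary $R$ has a vector $E(\Sigma)\in H_R$, such that $Z(\ol\Sigma\cup_R\Sigma')=\ip{E(\Sigma)}{E(\Sigma')}$. If the only label is a decoration, $E(\Sigma)$ is the vector of Lemma \ref{lem:small} contracted with it.
\end{itemize}
\end{definition}

By Lemma \ref{lem:small}, contraction defines an evaluation whose only labels are decorations. We call it the \emph{basic evaluation}. A single elliptic object over $M$ is the special case $U=V=M$.

We use three operations on surfaces.

\emph{Flattening} at a point means precomposing the map with a radial self-map in a holomorphic chart. This self-map collapses $|z|\le\epsilon$ to the centre, stretches $\epsilon\le|z|\le2\epsilon$ linearly, and is the identity elsewhere.

\emph{Plumbing} applies to a surface $X=X^\circ\cup D\cup\ol D$ with two interior discs on which the map has the same constant value $x$. The result is $X^t=X^\circ\cup A_t$. The anomaly elements of $X$, $D$ and $A_t$ determine those of $X^\circ$ and $X^t$, independently of all maps.

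A \emph{band sum} is the same operation at two boundary points: two half-discs with the same constant value are replaced by half of $A_t$. We give a band sum an arbitrary anomaly element. Up to a non-zero scalar, its double is a plumbing of the double.

\begin{lemma}\label{lem:plumb}
Let $Z$ be an evaluation and $X$ a closed labelled surface. Flattening $X$ at finitely many interior points changes $Z(X)$ by an amount that tends to zero with $\epsilon$. Plumbing at disjoint pairs of discs with values $x_1,\dots,x_m$ gives
\[
\lim_{t\to0}Z(X^t)=Z(X)\prod_j\|\Omega_{x_j}\|^{-2}.
\]
\end{lemma}

\begin{proof}
By (Z2) we can replace small discs around the points, or the annuli $A_t$, by decorations. These converge by Lemma \ref{lem:cont} and (E5), respectively. Now use (Z1), and then (Z2) again.
\end{proof}

\begin{lemma}\label{lem:disc}
Let $E$ be an elliptic object over a space $O$.
\begin{itemize}
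\item[(a)] For $x,y$ in the same component of $O$, there is a disc $\Theta$ over $O$ with $E(\Theta)\ne0$ whose map is constant near two boundary points, with values $x$ and $y$.
\item[(b)] Every loop in $O$ is homotopic to a curve $S$ with $H_S\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), pull back along a piecewise linear path, so that $O=[0,1]$. Write $x\sim y$ if such a disc exists. The relation is symmetric. It is transitive: the band sum of two such discs at the common value is a disc, and for small $t$ its double has non-zero partition function by Lemma \ref{lem:plumb}.

Fix a smooth function $\chi:D\to[0,1]$ that is $0$ near $-1$ and $1$ near $1$. The maps $x+(y-x)\chi$ converge to the constant map as $y\to x$. By (E4) and $\Omega_x\ne0$, we have $x\sim y$ for all $y$ near $x$. So the equivalence classes are open, and there is only one.

For (b), apply this to a closed piecewise linear path, and join the two distinguished points of the disc by a band. For small $t$ the resulting annulus has a non-zero vector, again by Lemma \ref{lem:plumb}. One of its boundary circles is homotopic to the given loop.
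\end{proof}

\subsection{Positivity and Factorization}

The \emph{degree} of a curve $S$ is the image of its homology class under the Mayer--Vietoris boundary map $\h_1(M)\to\h_0(W)$. Small curves and boundaries of surfaces have degree zero.

To compute the degree, choose a finite set $P\subset S$ that divides the components that are not small into closed arcs lying alternately over $U$ and over $V$. Then $\deg S=\sum_{p\in P}\pm[\varphi(p)]$. The sign records whether $S$ passes at $p$ from a $U$-arc to a $V$-arc or the other way round.

If $\deg S=0$, we can divide $P$ into pairs $(p,q)$ of opposite signs whose images lie in the same component of $W$. For each pair choose a disc over $W$ as in Lemma \ref{lem:disc}, with boundary points $p',q'$ over $\varphi(p),\varphi(q)$. Let $\Theta$ be the disjoint union of these discs.

Suppose that $S$ is part of the boundary of a surface whose map is constant near $P$, and form the band sums with $\Theta$ at all pairs $(p,p')$ and $(q,q')$. A $U$-arc that arrives at $p$ now continues along $\partial\Theta$ from $p'$ to $q'$, and then along the $U$-arc that leaves $q$. The $V$-arcs use the other half of $\partial\Theta$. Thus
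\begin{equation}\label{eq:reconnect}
\text{the band sums replace } S\sqcup\partial\Theta \text{ by a small curve.}
\end{equation}

Fix an evaluation. On the vector space freely generated by the labelled surfaces with free boundary $S$, consider the Hermitian form
\[
\ip{\Sigma}{\Sigma'}=Z(\ol\Sigma\cup_S\Sigma').
\]
Call $S$ \emph{admissible} if there is a labelled surface $Y$ with $\ip YY>0$ whose free boundary has degree $\deg S$. Curves of degree zero are admissible, with $Y=\emptyset$. Admissible curves are closed under disjoint union and reversal of orientation.

\begin{proposition}\label{prop:pos}
If $S$ is admissible, the form is positive semi-definite.
\end{proposition}

\begin{proof}
Let $\Sigma_1,\dots,\Sigma_n$ have free boundary $S$, and put $G_{ik}=\ip{\Sigma_i}{\Sigma_k}$. Replacing each $\Sigma_i$ by $\Sigma_i\sqcup\ol Y$ multiplies $G$ by a positive number. So we may assume that $\deg S=0$. Choose $P$ and $\Theta$ as above. If $P$ is empty, (Z3) applies.

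The boundary identifications are analytic, so the underlying Riemann surfaces have a common collar $C$ of $S$. Write $\Sigma_i=C\cup\Sigma_i'$, with one fixed anomaly element on $C$. The maps on $C$ may depend on $i$. Flatten all $\Sigma_i$ at $P$, using the same half-disc charts in $C$. The new surfaces again have a common free boundary, with arcs alternately over $U$ and $V$. On $\ol{\Sigma_i}\cup\Sigma_k$ this is a flattening at interior points, so $G$ changes arbitrarily little by Lemma \ref{lem:plumb}. We may therefore assume that all maps are constant on fixed half-discs around $P$.

Let $C^t$ be the band sum of $C$ and $\Theta$, and let $\Sigma_i^t=C^t\cup\Sigma_i'$. By \eqref{eq:reconnect}, these surfaces have a common small free boundary $R$. As a Riemann surface, $\ol{C^t}\cup_RC^t$ is the plumbing of $(\ol C\cup_SC)\sqcup(\ol\Theta\cup\Theta)$. The anomaly element of the plumbing is $r_t$ times that of $\ol{C^t}\cup_RC^t$, for a number $r_t\in\C^\times$. This number depends neither on $i$ and $k$ nor on any map. By (Z3) and Lemma \ref{lem:plumb},
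\begin{equation}\label{eq:gram}
r_t\,\ip{E(\Sigma_i^t)}{E(\Sigma_k^t)}\longrightarrow\kappa\,G_{ik},
\qquad
\kappa=\|E(\Theta)\|^2\prod_{p\in P}\|\Omega_{\varphi(p)}\|^{-2}>0.
\end{equation}

It remains to control the phase of $r_t$. Apply the same computation with all maps constant, to the single surface obtained by capping the inner boundary of $C$ with discs. This surface and $\Theta$ are unions of discs, so their vectors are non-zero by (E5). The limit in \eqref{eq:gram} is then strictly positive, and the inner product on the left is non-negative. Hence $r_t/|r_t|\to1$.

We can thus replace $r_t$ by $|r_t|$ in \eqref{eq:gram}. This exhibits $\kappa G$ as a limit of positive semi-definite matrices.
\end{proof}

For admissible $S$, let $K_S$ be the Hilbert space obtained by dividing out null vectors and completing. We write $[\Sigma]\in K_S$ for the class of $\Sigma$. By (Z1) it depends continuously on the decoration. Isomorphisms of curves act unitarily, and $\Sigma\mapsto\ol\Sigma$ identifies $K_{\ol S}$ with $\ol{K_S}$.

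\begin{proposition}\label{prop:fact}
Let $S$ and $S'$ be admissible, and let $Y$ be as above for $S$. Disjoint union induces a unitary $K_S\otimes K_{S'}\to K_{S\sqcup S'}$. More precisely, a dense subspace is spanned by classes $[\Sigma_1\sqcup\Sigma_2]$ in which $\Sigma_1$ has free boundary $S$, and carries only the labels of $Y$ and a decoration.
\end{proposition}

\begin{proof}
The map is isometric by multiplicativity. Let $\Sigma$ have free boundary $S\sqcup S'$, and let $C$ be a collar of $S$. Replace $\Sigma$ by $\Sigma\sqcup(\ol Y\cup Y)$, which multiplies its class by a positive number. Then $\Sigma=\Sigma_1\cup_T\Sigma_2$, where $\Sigma_1=C\sqcup Y$ and $T$ is an interior curve of degree zero.

Choose $P$ and $\Theta$ for $T$. Flatten $\Sigma$ at $P$, in charts in which $T$ is the real axis. Then plumb it at $P$ with the closed surface $\ol\Theta\cup\Theta$, and call the result $\Sigma^t$. Expand $\|[\Sigma]-\kappa^{-1}[\Sigma^t]\|^2$ into values of $Z$, with $\kappa$ as in \eqref{eq:gram}. Lemma \ref{lem:plumb} shows that it tends to zero if first $t\to0$ and then $\epsilon\to0$.

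The surface $\Sigma^t$ is the union of the band sum of $\Sigma_1$ with $\Theta$ and the band sum of $\Sigma_2$ with $\ol\Theta$. By \eqref{eq:reconnect}, these meet along a small curve. A thin neighbourhood $N$ of that curve has small boundary. By (Z2), $[\Sigma^t]$ is the class of the disjoint union of the two remaining pieces, decorated by $E(N)$. Finally, approximate $E(N)$ by finite sums of elementary tensors. Do the same for the original decoration if it involves both pieces.
\end{proof}

\begin{lemma}\label{lem:sew}
Let $S_1,S,S_2$ be admissible. Let $\Sigma_1$ and $\Sigma_2$ be labelled surfaces with free boundaries $S_1\sqcup S$ and $\ol S\sqcup S_2$. Then $[\Sigma_1\cup_S\Sigma_2]$ is the contraction of $[\Sigma_1]$ and $[\Sigma_2]$ along $K_S$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:fact} it suffices to test against $[X_1]\otimes[X_2]$, where $X_i$ has free boundary $S_i$. The partial inner product of $[X_i]$ with $[\Sigma_i]$ is $[\ol{X_i}\cup\Sigma_i]$, because both have the same inner product with every labelled surface. The pairing of these two vectors is $Z(\ol{X_1}\cup\Sigma_1\cup\Sigma_2\cup\ol{X_2})$, as required.
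\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{Curves of Non-zero Degree}\label{sec:charged}

Write $K^0_S$ for the Hilbert spaces of the basic evaluation. They are defined for curves of degree zero. If $W$ is connected, these are all curves. In general, a curve of non-zero degree is not the free boundary of any decorated surface, and we need new labels.

For a curve $\gamma$ put $\mathcal A_\gamma=K^0_{\gamma\sqcup\ol\gamma}$. Regard its generators as bordisms from $\gamma$ to $\gamma$. Sewing defines a product of generators, and reflection defines an antiunitary involution $*$. By Proposition \ref{prop:fact}, exchanging the two copies of $\ol\gamma$ defines a unitary $\sigma$ on $\mathcal A_\gamma\otimes\mathcal A_\gamma$. We have
\begin{equation}\label{eq:swap}
\ip{a\otimes b}{\sigma(c\otimes d)}=\ip{ad^*}{cb^*},
\qquad
\ip{ab}{c}=\ip{b}{a^*c}=\ip{a}{cb^*},
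\end{equation}
because on generators the two sides of each identity evaluate the same closed surface. The first identity gives $\|ab\|\le\|a\|\,\|b\|$. So the product extends to $\mathcal A_\gamma$, and makes it an $H^*$-algebra.

We use Ambrose's structure theorem \cite{Am}: every $H^*$-algebra is the orthogonal sum of an ideal with zero multiplication and of full algebras of Hilbert--Schmidt operators, each with a rescaled inner product. In particular, if the multiplication is non-zero, there is an element $p=p^*=p^2\neq0$ with $p\mathcal A_\gamma p=\C p$.

\begin{lemma}\label{lem:proj}
Every non-zero degree that occurs is the degree of a curve $\gamma$ for which $\mathcal A_\gamma$ contains such an element $p$. This element satisfies $\|p\|=1$ and $\sigma(p\otimes p)=p\otimes p$.
\end{lemma}

\begin{proof}
Take a curve of the given degree, discard its small components, and divide the others into arcs alternately over $U$ and $V$. Replace each arc by a disc as in Lemma \ref{lem:disc}, over $U$ or $V$ and with the same end values. Join consecutive discs by bands. The double $X$ of the resulting annuli has $Z(X)\ne0$ for small $t$, by Lemma \ref{lem:plumb}. The cores of the annuli form a curve of the given degree.

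Cut $X$ along three parallel copies of this curve, and let $\gamma$ be the middle one. Let $c_1$ and $c_2$ be the two thin bordisms adjacent to $\gamma$, so that $c_1c_2$ is their union along $\gamma$. All surfaces in the following computation have boundary of degree zero, and so have classes in the spaces $K^0$. The number $Z(X)$ is a pairing of $[c_1c_2]$ with another class, so $[c_1c_2]\neq0$. Put $b=c_1^*c_1$, a bordism from $\gamma$ to $\gamma$. The identities
\[
\|c_1c_2\|^2=\ip{b}{c_2c_2^*},\qquad
\|b\|^2=\ip{c_1}{c_1b},\qquad
\|c_1b\|^2=\ip{b}{b^2}
\]
show in turn that $[b]$, $[c_1b]$ and $[b^2]$ are non-zero. Thus $p$ exists.

For $b\in\mathcal A_\gamma$ we have $pb^*p=\|p\|^{-2}\ip bp\,p$. By \eqref{eq:swap},
\[
\ip{a\otimes b}{\sigma(p\otimes p)}=\ip{ap}{pb^*}=\ip{a}{pb^*p}=\|p\|^{-2}\ip ap\ip bp .
\]
Hence $\sigma(p\otimes p)=\|p\|^{-2}\,p\otimes p$. Since $\sigma$ is unitary, $\|p\|=1$.
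\end{proof}

The degrees that occur form a subgroup of $\h_0(W)$, and hence a free abelian group. Choose a basis, and for each basis element a pair $(\gamma_a,p_a)$ as in Lemma \ref{lem:proj}. A \emph{mark} is an identification of a union of boundary circles with some $\gamma_a$ or $\ol{\gamma_a}$. We now permit both decorations and marks as labels.

Let $\Sigma$ be a labelled surface with small free boundary $R$. Its total boundary has degree zero, so for every $a$ it has equally many marks $\gamma_a$ and $\ol{\gamma_a}$, say $n_a$. Match them in pairs. Regarding the marked circles as free, we obtain a class in
\[
K^0_R\otimes\bigotimes_a\mathcal A_{\gamma_a}^{\otimes n_a}.
\]
Here $K^0_R=H_R$, by (Z3) for the basic evaluation and (E3) for $E_U$ and $E_V$. Define $E(\Sigma)\in H_R$ by taking the partial inner product with $\bigotimes_ap_a^{\otimes n_a}$. For $R=\emptyset$ this defines $Z(\Sigma)$.

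\begin{lemma}\label{lem:ext}
This is an evaluation, and all curves are admissible for it.
\end{lemma}

\begin{proof}
Two matchings differ by permutations of the copies of the curves $\ol{\gamma_a}$. Transpositions fix $p_a^{\otimes n_a}$ by Lemma \ref{lem:proj}, so the definition does not depend on the matching.

For a disjoint union of closed labelled surfaces, or for a union along a small curve, we may therefore match within each part. Multiplicativity and (Z3) then follow from Lemma \ref{lem:sew} and $p_a^*=p_a$. The remaining parts of (Z1), and (Z2), already hold for the classes in the spaces $K^0$.

Since $p_ap_a\ne0$, some decorated surface $y$ from $\gamma_a$ to $\gamma_a$ has $yp_a\ne0$. Mark its incoming boundary. The resulting surface $Y$ has free boundary $\gamma_a$, and $\ip YY=\ip{p_a}{y^*y}=\|yp_a\|^2>0$. Disjoint unions of such surfaces and their conjugates realize all degrees.
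\end{proof}

\subsection{Existence and Uniqueness}

\begin{proof}[Proof of Theorem \ref{th:A}]
Use the evaluation of Lemma \ref{lem:ext}. Assign to a curve $S$ the Hilbert space $K_S$, and to a surface $\Sigma$ its class $[\Sigma]$. Axiom (E1) follows from Proposition \ref{prop:fact}, and (E2) from Lemma \ref{lem:sew}. For (E3), write a labelled surface as the union of a collar of its free boundary and the rest, and apply Lemma \ref{lem:sew}. Axiom (E4) is part of Lemma \ref{lem:small}.

For small $R$, the map $[\Sigma]\mapsto E(\Sigma)$ is an isometry $K_R\to H_R$ by (Z3). It is onto by (E3) for $E_U$ and $E_V$. These unitaries are the required isomorphisms over $U$ and $V$, and they give (E5). This proves existence.

Let $E'$ be another elliptic object over $M$ with compatible isomorphisms to $E_U$ and $E_V$. By (E2), it assigns to surfaces with small boundary the vectors of Lemma \ref{lem:small}. It defines an evaluation in which arbitrary boundary curves may be labelled by vectors of $E'$. By (E3), the Hilbert spaces of this evaluation are the spaces $H'_S$.

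For $\deg S=0$, the assignment $[\Sigma]\mapsto E'(\Sigma)$ is an isometry $K^0_S\to H'_S$. Apply Proposition \ref{prop:fact} to the evaluation of $E'$, with $Y=\emptyset$ and $S'=\emptyset$. It shows that this isometry is onto. Hence $\mathcal A_{\gamma_a}$ is the algebra of Hilbert--Schmidt operators on $H'_{\gamma_a}$, and $p_a=e_a\otimes\ol{e_a}$ for a unit vector $e_a$.

Interpret marks in $E'$ as contraction with $e_a$ or $\ol{e_a}$. This reproduces the evaluation of Lemma \ref{lem:ext}, and so defines isometries $K_S\to H'_S$ for all $S$. They are onto by Proposition \ref{prop:fact}, now applied with the surfaces $Y$ of Lemma \ref{lem:ext}. By construction they form an isomorphism of elliptic objects that extends the given identifications.
\end{proof}

\section{Arbitrary Covers}

In this section all spaces are finite-dimensional, and we write $\h^k(O)$ for $\h^k(O,\T)$. Every open cover of such a space has a refinement whose members can be sorted into finitely many families of pairwise disjoint sets. Isomorphisms over disjoint open sets combine to an isomorphism over their union. We can therefore argue by induction over finite covers.

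A class $\chi\in\h^1(O)$ acts on every elliptic object over $O$, by multiplying $H_S$ with $\chi([S])$. This automorphism is locally the identity.

\begin{lemma}\label{lem:aut}
Every automorphism that is locally the identity comes from a unique class in $\h^1(O)$.
\end{lemma}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:disc} (b).

Suppose first that $O=U\cup V$, and that $\alpha$ is the identity over $U$ and over $V$. For $\deg S=0$, decorated surfaces span a dense subspace of $H_S$, as shown in the proof of Theorem \ref{th:A}. So $\alpha_S=1$. Applied to $S\sqcup\ol{S'}$, this gives $\alpha_S\otimes\ol{\alpha_{S'}}=1$ whenever $\deg S=\deg S'$. Thus $\alpha$ acts on each non-zero $H_S$ by a scalar that depends only on $\deg S$. All degrees occur, by Lemma \ref{lem:disc} (b), and the scalar is multiplicative. It therefore defines a class in $\h^1(O)$.

In general, use induction on the size of a finite cover over whose members $\alpha$ is the identity. Write $O=U\cup V$, where $\alpha|_V=1$ and, by induction, $\alpha|_U=\chi_U$. By uniqueness, $\chi_U$ vanishes on $U\cap V$. So it extends to a class $\chi$ on $O$ that vanishes on $V$. The first case applies to $\alpha\chi^{-1}$.
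\end{proof}

A singular 2-cocycle $b$ with values in $\T$ defines an elliptic object $L_b$ with trivial anomaly, the transgression of the corresponding flat gerbe. Its line for $S$ is generated by unit vectors $[z]$, one for each fundamental cycle $z$ of $S$. The relations are $[z+\partial v]=b(\varphi_*v)[z]$ for 2-chains $v$ in $S$. The vector of a surface with relative fundamental cycle $u$ is $b(\varphi_*u)^{-1}[\partial u]$.

A primitive of $b$ trivializes $L_b$, and two such trivializations differ by the action of a class in $\h^1$. Hence there is a canonical local isomorphism between $E\otimes L_b$ and $E$. If $b$ has primitives over $U$ and $V$, the two trivializations differ by a class $\chi\in\h^1(U\cap V)$ whose Mayer--Vietoris coboundary is $[b]$. Every $\chi$ arises in this way.

\begin{lemma}\label{lem:diff}
Given a local isomorphism from $E$ to $E'$ over $O$, there is a unique class $[b]\in\h^2(O)$ such that the induced local isomorphism from $E\otimes L_b$ to $E'$ comes from an isomorphism.
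\end{lemma}

We call $[b]$ the \emph{difference class}. By uniqueness it is natural under pullback.

\begin{proof}
For uniqueness, suppose that the canonical local isomorphism from $E\otimes L_b$ to $E$ comes from an isomorphism. We show that $[b]=0$, by induction on the size of a finite cover over whose members $b$ is exact. We may assume that $O=U\cup V$, with primitives over $U$ and $V$. These turn the isomorphism into automorphisms over $U$ and $V$, which by Lemma \ref{lem:aut} are classes $\chi_U$ and $\chi_V$. The class $\chi$ above is the difference of their restrictions, so its coboundary $[b]$ vanishes.

For existence, use induction on the size of a finite cover over whose members the local isomorphism comes from isomorphisms. We may assume that $O=U\cup V$, with difference classes over $U$ and $V$. By uniqueness they agree over $U\cap V$, so they extend to $O$. After twisting $E$ by an extension, we have isomorphisms over $U$ and $V$. By Lemma \ref{lem:aut} they differ over $U\cap V$ by a class $\chi$. A further twist, by a cocycle with suitable primitives over $U$ and $V$, makes them agree. The uniqueness part of Theorem \ref{th:A} now gives an isomorphism over $O$.
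\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}]
Any two solutions are related by a canonical local isomorphism. Lemmata \ref{lem:aut} and \ref{lem:diff} thus give the statements about $\h^1$ and $\h^2$.

For a simplex $\tau$ of $M$, let $O_\tau$ be the open star of its barycentre in the barycentric subdivision. Subdivide $M$ so finely that, for every simplex $\rho$, the union of the sets $O_\tau$ over all faces $\tau$ of $\rho$ lies in one member of the cover. Put $N_k=\bigcup_{\dim\tau\le k}O_\tau$. This set deformation retracts onto the $k$-skeleton. The sets $O_\tau$ with $\dim\tau=k$ are disjoint and contractible, and $O_\tau\cap N_{k-1}\simeq\partial\tau$. Over each $O_\tau$ there is a solution, unique up to isomorphism.

Suppose that a solution over $N_{k-1}$ is given. Comparing it with the solutions over the sets $O_\tau$ gives difference classes in $\h^2(\partial\tau)$, one for each $k$-simplex. By Theorem \ref{th:A} and Lemma \ref{lem:diff}, the solution extends to $N_k$ if and only if they all vanish. These groups are zero unless $k=3$. So a solution over $N_2$ exists, and its difference classes form a simplicial cochain $o\in C^3(M,\T)$. The solution extends to $M$ if and only if $o=0$.

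The solutions over $N_2$ form a torsor over $\h^2(N_2)=C^2(M,\T)/\delta C^1(M,\T)$. Twisting by a 2-cochain changes $o$ by its coboundary. Hence $o$ is well defined modulo coboundaries, and it is a coboundary if and only if a solution over $M$ exists.

On a subcomplex that lies in one member $U_i$ of the cover, $o$ is the coboundary of the difference class between our solution and $E_i$ over the 2-skeleton. Applied to a 4-simplex, this shows that $o$ is a cocycle. Together with the naturality of difference classes, it also shows that $[o]\in\h^3(M)$ is unchanged under subdivision and natural under simplicial maps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:D}]
We have $\h^k(B)=\h^k(G,\T)$ for $k\le3$, so the first two statements follow from Theorem \ref{th:B}.

Maps from a closed surface to $B$ classify isomorphic bundles if and only if they are homotopic. The homotopy can be chosen Lipschitz. By a partition of unity, it splits into finitely many steps of the following kind. Each step changes the map only inside a disc, and keeps the image of that disc in an open set over which the coupling is isomorphic to the constant object $E_0$. Such a step does not change the vector of the disc, and hence does not change $Z$.
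\end{proof}

\section{The Classifying Space}

We attach polyhedra as in the proof of Brown's representability theorem \cite{Br}. Theorem \ref{th:A} allows us to do this with elliptic objects themselves, rather than with their concordance classes.

\begin{proof}[Proof of Theorem \ref{th:C}]
We construct an increasing family of simplicial complexes $X_\alpha$ with compatible elliptic objects $E_\alpha$, indexed by the ordinals up to the first uncountable ordinal $\omega_1$. Start with $X_0=\emptyset$. At limit ordinals take the union. This defines an elliptic object, since every curve, surface and convergent sequence lies in a finite subcomplex.

Given $X_\alpha$, consider all tuples $(K,L,f,F,\theta)$ of the following kind. Here $K$ is a countable, locally finite complex with a subcomplex $L$, the map $f:L\to X_\alpha$ is simplicial, $F$ is an elliptic object over $K$, and $\theta:f^*E_\alpha\cong F|_L$ is an isomorphism. Up to isomorphism these tuples form a set, because (E3) bounds the dimensions of the Hilbert spaces. For one representative of each class, attach to $X_\alpha$ the complex
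\[
\mathrm{Cyl}(f)\;\cup_{L\times0}\;L\times[0,1]\;\cup_{L\times1}\;K,
\]
where $\mathrm{Cyl}(f)$ is the simplicial mapping cylinder. Call the result $X_{\alpha+1}$.

Let $U$ be the complement of the copies of $K$, and let $V$ be the disjoint union of the sets $L\times(0,1]\cup K$. Pull $E_\alpha$ back along the retraction $U\to X_\alpha$. Pull the objects $F$ back along the retraction of $V$ onto the copies of $K$. The isomorphisms $\theta$ identify the two over $U\cap V=\coprod L\times(0,1)$. Theorem \ref{th:A} provides $E_{\alpha+1}$. For every tuple, the inclusion $i:K\to X_{\alpha+1}$ satisfies
\begin{equation}\label{eq:ext}
i^*E_{\alpha+1}\cong F
\qquad\text{and}\qquad
i|_L\simeq f.
\end{equation}

Put $\mathfrak E=X_{\omega_1}$. A simplicial map from a countable complex to $\mathfrak E$ factors through some $X_\alpha$ with $\alpha<\omega_1$. So a map $i$ as in \eqref{eq:ext} exists for every tuple with target $\mathfrak E$.

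By simplicial approximation, maps $M\to\mathfrak E$ and homotopies between them can be chosen piecewise linear. Pullback therefore defines a map from $[M,\mathfrak E]$ to the set of concordance classes. It is natural in $M$, because a piecewise smooth map is linearly homotopic to its simplicial approximations.

The case $(K,L)=(M,\emptyset)$ shows that every elliptic object over $M$ is isomorphic to a pullback. Suppose that the pullbacks along $f_0$ and $f_1$ are the ends of an elliptic object over $M\times[0,1]$. Then the case $(K,L)=(M\times[0,1],M\times\{0,1\})$ shows that $f_0\simeq f_1$. Hence the map is bijective.

The last statement of the theorem holds because $U\cup V$ is the homotopy pushout of $U$ and $V$ over $U\cap V$.
\end{proof}

\appendix

\section{Convergence and Piecewise Smooth Maps}\label{app:A}

We call a locally Lipschitz map $f$ \emph{piecewise smooth} if every compact subset of its domain is covered by finitely many closed sets $F_j$ on which $f$ agrees with smooth maps $f_j$ between the ambient Euclidean spaces. Smooth maps, piecewise linear maps, smooth triangulations and their inverses are examples.

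\begin{lemma}
If $f$ is piecewise smooth and $\varphi_n\to\varphi$, then $f\circ\varphi_n\to f\circ\varphi$.
\end{lemma}

\begin{proof}
The composites are uniformly Lipschitz and converge uniformly. For every Lipschitz map $\psi$ we have $\mathrm d(f\circ\psi)=\mathrm df_j(\psi)\,\mathrm d\psi$ almost everywhere on $\psi^{-1}(F_j)$.

Every subsequence has a further subsequence along which $\mathrm d\varphi_n\to\mathrm d\varphi$ almost everywhere. If $F_j$ contains $\varphi_n(z)$ for infinitely many $n$, it contains $\varphi(z)$. So $\mathrm d(f\circ\varphi_n)\to\mathrm d(f\circ\varphi)$ almost everywhere along this subsequence. Dominated convergence finishes the proof.
\end{proof}

\section{A Remark about the Hypotheses}\label{app:B}

The sewing law alone does not imply Theorem \ref{th:A}. Consider the commutative Frobenius algebra $A=\C[x,y]/(x^2,y^2)$, whose Frobenius form is the coefficient of $xy$. It defines a topological field theory, which is not unitary and does not satisfy (E5). The substitution $x\mapsto3x$, $y\mapsto y/3$ is an automorphism $g$ with $\operatorname{tr}g=16/3$.

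Cover the circle by two intervals, and put the constant theory over each. Identify the two by $1$ on one component of the intersection and by $g$ on the other. Suppose there were a glued theory with values in Hilbert spaces and Hilbert--Schmidt operators. Let $T$ be the operator of a product cylinder over a loop of degree one. Cutting tori in both directions would give $\operatorname{tr}T^n=16/3$ for all $n\ge2$. By Lidskii's theorem, $T$ would then have $1$ as its only non-zero eigenvalue, with multiplicity $16/3$. This is impossible.

\section*{Table of Notations}
\addcontentsline{toc}{section}{Table of Notations}

\begin{tabular}{@{}lll@{}}
$H_S$, $E(\Sigma)$, $Z(\Sigma)$ & Hilbert spaces, vectors and partition function & Section 2.1\\
$D$, $A_t$, $\Omega_x$ & Unit disc, annulus and vacuum vector & Section 2.1\\
$\deg S$ & Mayer--Vietoris boundary of a curve & Section 3.3\\
$\Theta$ & Discs over $U\cap V$ used for reconnection & Section 3.3\\
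$K_S$, $K^0_S$ & Hilbert spaces of an evaluation, and of the basic one & Sections 3.3, 4.1\\
$\mathcal A_\gamma$ & $H^*$-algebra of bordisms from $\gamma$ to $\gamma$ & Section 4.1\\
$L_b$ & Elliptic object of a flat gerbe & Section 5\\
$\mathfrak E$ & Classifying space & Section 6
\end{tabular}

\begin{thebibliography}{BHMV95}

\bibitem[Amb45]{Am}
W.~Ambrose, ``Structure theorems for a special class of Banach algebras''. \emph{Trans. Amer. Math. Soc.} 57:364--386, 1945.

\bibitem[BE13]{BE}
D.~Berwick-Evans, ``Perturbative sigma models, elliptic cohomology and the Witten genus''. arXiv:1311.6836.

\bibitem[BHMV95]{BHMV}
C.~Blanchet, N.~Habegger, G.~Masbaum and P.~Vogel, ``Topological quantum field theories derived from the Kauffman bracket''. \emph{Topology} 34:883--927, 1995.

\bibitem[Bro62]{Br}
E.~H.~Brown, ``Cohomology theories''. \emph{Ann. of Math.} 75:467--484, 1962.

\bibitem[BTW04]{BTW}
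U.~Bunke, P.~Turner and S.~Willerton, ``Gerbes and homotopy quantum field theories''. \emph{Algebr. Geom. Topol.} 4:407--437, 2004.

\bibitem[DLM00]{DLM}
C.~Dong, H.~Li and G.~Mason, ``Modular-invariance of trace functions in orbifold theory and generalized moonshine''. \emph{Commun. Math. Phys.} 214:1--56, 2000.

\bibitem[DW90]{DW}
R.~Dijkgraaf and E.~Witten, ``Topological gauge theories and group cohomology''. \emph{Commun. Math. Phys.} 129:393--429, 1990.

\bibitem[FS87]{FS}
D.~Friedan and S.~Shenker, ``The analytic geometry of two-dimensional conformal field theory''. \emph{Nucl. Phys. B} 281:509--545, 1987.

\bibitem[GP20]{GP}
D.~Grady and D.~Pavlov, ``Extended field theories are local and have classifying spaces''. arXiv:2011.01208.

\bibitem[MS26]{MS}
A.~Mar\'in-Salvador, ``Twisted representations of conformal nets and crossed balanced tensor categories''. arXiv:2606.03623.

\bibitem[MW26]{MW}
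J.~McNamara and Z.~Wang, ``Wormholes as red herrings: reflection positivity and the reconstruction of unitary quantum field theories''. arXiv:2607.01322.

\bibitem[M\"ug05]{Mu}
M.~M\"uger, ``Conformal orbifold theories and braided crossed $G$-categories''. \emph{Commun. Math. Phys.} 260:727--762, 2005.

\bibitem[Seg74]{Se74}
G.~Segal, ``Categories and cohomology theories''. \emph{Topology} 13:293--312, 1974.

\bibitem[Seg88]{Se88}
G.~Segal, ``Elliptic cohomology''. S\'eminaire Bourbaki, Exp.~695, \emph{Ast\'erisque} 161--162:187--201, 1988.

\bibitem[Seg04]{Se04}
G.~Segal, ``The definition of conformal field theory''. In \emph{Topology, Geometry and Quantum Field Theory}, London Math. Soc. Lecture Note Ser. 308, 421--577. Cambridge Univ. Press, 2004.

\bibitem[ST04]{ST}
S.~Stolz and P.~Teichner, ``What is an elliptic object?'' In \emph{Topology, Geometry and Quantum Field Theory}, London Math. Soc. Lecture Note Ser. 308, 247--343. Cambridge Univ. Press, 2004.

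\bibitem[Vaf86]{Va}
C.~Vafa, ``Modular invariance and discrete torsion on orbifolds''. \emph{Nucl. Phys. B} 273:592--606, 1986.

\bibitem[Wal10]{W2}
K.~Waldorf, ``Transgression to loop spaces and its inverse, II: Gerbes and fusion bundles with connection''. arXiv:1004.0031.

\bibitem[Wal11]{W3}
K.~Waldorf, ``Transgression to loop spaces and its inverse, III: Gerbes and thin fusion bundles''. arXiv:1109.0480.

\end{thebibliography}
\end{document}
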